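\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\z}{\mathfrak z}
\newcommand{\da}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\rr}{\rightrightarrows}
\newcommand{\et}{\mathsf t}
\newcommand{\eb}{\mathsf b}
\newcommand{\el}{\mathsf l}
\newcommand{\er}{\mathsf r}
\newcommand{\iv}{^{\mathrm v}}
\newcommand{\ih}{^{\mathrm h}}
\DeclareMathOperator{\Row}{Row}
\DeclareMathOperator{\Col}{Col}

\begin{document}

\title{Integrability of double Lie algebroids via double monodromy}
\author{Claude}
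\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a necessary and sufficient condition for a double Lie algebroid to integrate to a double Lie groupoid. No transitivity is assumed. Apart from the integrability of ordinary Lie algebroids there is a single obstruction: a family of subgroups of the core, the \emph{double monodromy}, must be uniformly discrete. The same criterion holds for LA-groupoids, and it decides which Poisson groupoids integrate to symplectic double groupoids.

The obstruction vanishes if the two core-anchors are jointly injective over a dense set. If one core-anchor is surjective, it is computed from the core diagram and a flat connection, which together determine the double Lie algebroid. Finally, the monodromy of the dilogarithm yields a finite-dimensional double Lie algebra that no double Lie group integrates.
\end{abstract}

\tableofcontents

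\section{Introduction}

Mackenzie differentiated double Lie groupoids in two steps \cite{Ma92,Ma00}. The first produces an LA-groupoid and the second a double Lie algebroid. Bursztyn, Cabrera and del Hoyo reversed the second step \cite{BCH16}, and the obstructions to doing so are computed in \cite{BCO18}.

The first step has been reversed only in special cases. Lu and Weinstein treat the cotangent bundles of Poisson Lie groups \cite{LW89}. \'Alvarez extends their construction to Lie bialgebroids whose Courant algebroid is transitive with integrable Atiyah algebroid \cite{Al24}. Stefanini assumes that the top Lie algebroid is integrable and that paths and homotopies lift along the source map \cite{St09}. Angulo treats LA-groups whose anchor has constant rank, and records the general problem as open \cite{An26}. Jotz Lean and Mackenzie consider double Lie algebroids that are \emph{transitive}, meaning that both core-anchors are surjective \cite{JM21}. They prove that these are determined by their core diagrams, and that they are integrable if their sides and core are. The present paper solves the integrability problem for arbitrary double Lie algebroids.

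\medskip

The double source map of a double Lie groupoid is required here to be a submersion. If it is also surjective, the double Lie groupoid is called \emph{full} \cite{MT11}. Fullness is part of the definition in \cite{BM92,JM21}. It is dropped here, as in \cite{St09,MT11}, because it already fails for the examples of Lu and Weinstein.

Let $(D;A,B;M)$ be a double Lie algebroid with core $C$ and core-anchors $\da_A\colon C\to A$ and $\da_B\colon C\to B$. For $m\in M$ set
\[ \z_m=\ker\da_A\cap\ker\da_B\subseteq C_m. \]
If the Lie algebroids $B\to M$ and $D\to B$ are integrable, Section \ref{sec:path} constructs from paths a double groupoid $\W(D)$ and subgroups $\N_m(D)\subseteq\z_m$. Their union $\N(D)$ is the \emph{double monodromy}. A subset of a vector bundle is \emph{uniformly discrete} if some neighbourhood of the zero section contains none of its non-zero elements.

\begin{thm}\label{main}
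A double Lie algebroid $(D;A,B;M)$ is integrable if and only if the Lie algebroids $B\to M$ and $D\to B$ are integrable and $\N(D)$ is uniformly discrete.

In that case $\W(D)$ is a double Lie groupoid integrating $D$, with source-simply connected sides. Each morphism from $D$ to the double Lie algebroid of a double Lie groupoid $\Gamma$ integrates to a unique morphism $\W(D)\to\Gamma$.
\end{thm}

Theorem \ref{mainLA} is the version for LA-groupoids, and Theorem \ref{poisson} the one for Poisson groupoids. The next two theorems evaluate the criterion.

\begin{thm}\label{generic}
If $\z_m=0$ for all $m$ in a dense subset of $M$, then $D$ is integrable if and only if $A$ and $B$ are integrable.
\end{thm}

This covers all matched pairs of Lie algebroids, with no completeness assumption. The following result contains both main theorems of \cite{JM21}; see Section \ref{sec:onesided} for details.

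\begin{thm}\label{onesided}
Assume that $\da_B$ is surjective, and let $N$ be its kernel.
\begin{enumerate}
\item $D$ is determined by its core diagram and a flat $A$-connection on $N$.
\item Let $A$ and $B$ be integrable, and let $G$ be the source-simply connected groupoid of $A$. Then $D\to B$ is integrable, $\W(D)$ is full, and
\[ \N_m(D)=\{v\in\z_m\mid \exp v\in\Lambda^G_m\}. \]
Here $\Lambda^G$ is generated by the $G$-translates of the monodromy groups of the extension $N\to C\to B$.
\end{enumerate}
\end{thm}

The double monodromy is not a consequence of the obstructions of Crainic and Fernandes \cite{CF03}, and it appears even over a point.

\begin{thm}\label{counter}
There is a double Lie algebroid over a point, with $\dim A=4$, $\dim B=8$ and $\dim C=1$, that is not integrable. The Lie algebroids $D\to A$ and $D\to B$ are both integrable, and so is the top Lie algebroid of the LA-group integrating $D\to B$.
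\end{thm}

Two questions are not settled here. Outside the classes above, no formula for $\N(D)$ in terms of periods is given. Nor is it decided in general when an integration can be chosen full.

\subsection{The method and its antecedents}
The criterion is modelled on \cite{CF03}. The use of generators and relations is close to the associative completion of Fernandes and Michiels \cite{FM20}. The difficulty is to put a smooth structure on a double groupoid defined in this way. To this end, sets of germs of families of squares are themselves organised into a double groupoid, and a universal property then assigns such a set to each square. This adapts an idea of Pradines' holonomy construction \cite{AB92}, which Brown and \.I\c{c}en applied to the double groupoids of crossed modules \cite{BI03}.

Theorem \ref{generic} is a double analogue of Debord's theorem \cite{De01}. Section \ref{sec:onesided} uses the comma constructions of \cite{BM92,JM21}. The counterpart of Theorem \ref{onesided}(1) for double groupoids is due to Obster \cite{Ob26}, who also introduces the infinitesimal data.

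\subsection*{Outline of the paper}
Section \ref{sec:prelim} recalls double structures and local integration. Section \ref{sec:path} defines the double monodromy and shows that it obstructs integration. Section \ref{sec:smooth} proves the converse. Sections \ref{sec:generic}, \ref{sec:onesided} and \ref{sec:example} prove Theorems \ref{generic}, \ref{onesided} and \ref{counter}, and can be read independently of one another.

\subsection*{Notation and conventions}
Manifolds are second countable. The double base $M$ is Hausdorff, but spaces of arrows and of squares need not be. Anchors are written $\rho$. Maps are composed by juxtaposition, since $\circ$ denotes the vertical product.

\section{Preliminaries}\label{sec:prelim}
This section fixes the notation for double structures and states the results that are taken from the literature.

\subsection{Double groupoids and LA-groupoids}
A square $x$ in a double groupoid $(\Gamma;G,H;M)$ has top and bottom edges $\et x,\eb x\in G$, and left and right edges $\el x,\er x\in H$. The vertical product $x\circ y$ is defined if $\eb x=\et y$. Its units are $1_g$ for $g\in G$, and its inverses are written $x\iv$. The horizontal product $x\cdot y$ is defined if $\er x=\el y$, with units $1_h$ for $h\in H$ and inverses $x\ih$. All units at $m\in M$ are written $1_m$. The double source map is $(\eb,\er)\colon\Gamma\to G\times_MH$.

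An \textbf{LA-groupoid} $(\Omega;G,B;M)$ is a Lie groupoid $\Omega\rr B$ over a Lie groupoid $G\rr M$, where $\Omega\to G$ and $B\to M$ are Lie algebroids, the structure maps are Lie algebroid morphisms, and the source map is fibrewise surjective. Its source, target and product are written $\er$, $\el$ and $\cdot\,$. The composable pairs form a Lie algebroid $\Omega^{(2)}\to G^{(2)}$. The core is $C=\ker\er|_M$, with core-anchors $\da_A=\rho|_C$ and $\da_B=\el|_C$.

The LA-groupoid of a double Lie groupoid $\Gamma$ is the Lie algebroid of $\Gamma\rr G$. Differentiating $\Omega\rr B$ gives a double Lie algebroid with the same core and core-anchors \cite{Ma92,Ma00}.

\begin{thm}[{\cite[Theorem 5.3.5]{BCH16}, \cite[Theorem 3.14]{BCH22}}]\label{bch}
Let $(D;A,B;M)$ be a double Lie algebroid with $D\to B$ integrable. The source-simply connected groupoid $\Omega\rr B$ of $D\to B$ is an LA-groupoid, over the source-simply connected groupoid $G$ of $A$, and it integrates $D$. Each morphism from $D$ to the double Lie algebroid of an LA-groupoid $\Omega'$ integrates to a unique morphism $\Omega\to\Omega'$.
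\end{thm}

\subsection{Paths and local Lie groupoids}
Let $E\to Q$ be a Lie algebroid. Write $\Pi(E)\rr Q$ for the abstract groupoid of homotopy classes of $E$-paths \cite{CF03}. Paths and homotopies are Lie algebroid morphisms from $T[0,1]$ and $T[0,1]^2$ to $E$, so $\Pi$ is a functor. An element $v\in\ker\rho$ defines a constant path, with class $[v]$.

Over each Hausdorff open subset of $Q$, the Lie algebroid $E$ integrates to a local Lie groupoid, and morphisms integrate uniquely as germs along the units \cite{CMS20}. The germ at each unit is therefore canonical, and $\LL(E)$ denotes any one of these local groupoids. A statement holds for \emph{small} elements if it holds on some neighbourhood of each unit. The same word is used for elements of $E$ near the zero section.

A small $\lambda\in\LL(E)$ is joined to the unit by a short path in its source fibre. The logarithmic derivative of this path has a class $\ep(\lambda)\in\Pi(E)$. On small elements, $\ep$ is multiplicative and natural in $E$. The following standard facts are used.

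\begin{enumerate}
\item[(L1)] Each element of $\Pi(E)$ is a product of elements $\ep(\lambda)$, with the $\lambda$ in any prescribed neighbourhoods of the units.
\item[(L2)] Let $\varphi$ be a map to an abstract groupoid that is defined and multiplicative on small elements, and independent of the choice of $\LL(E)$ near each unit. Then there is a unique morphism $\Phi$ on $\Pi(E)$ with $\Phi\ep=\varphi$ on small elements.
\item[(L3)] The small isotropy elements of $\LL(E)$ are the $\exp v$ with $v\in\ker\rho$ small, and $\ep(\exp v)=[v]$. Near each unit, $\exp$ is the restriction of a local diffeomorphism $E\to\LL(E)$.
\item[(L4)] If $Q$ is Hausdorff, then $E$ is integrable if and only if $\{v\in\ker\rho\mid[v]=1\}$ is uniformly discrete. In that case $\Pi(E)$ is its source-simply connected Lie groupoid \cite{CF03}.
\end{enumerate}

Facts (L1)--(L3) do not need $Q$ to be Hausdorff. Indeed, a morphism $TS\to E$ integrates near each point of the diagonal to a map $\delta\colon S\times S\to\LL(E)$ with $\delta(p,q)\delta(q,r)=\delta(p,r)$. For a path, a fine subdivision gives (L1), and $\Phi$ is the product of the $\varphi(\delta(t_{i+1},t_i))$. For a homotopy, a fine grid shows that this product is invariant. For (L3), take the time-one flows of the invariant vector fields that have constant coefficients in a local frame. If such a flow ends in the isotropy, its base curve is an integral curve of period $1$ of a vector field with small Lipschitz constant, and so is constant.

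\subsection{The local double groupoid}\label{local}
Let $\Omega$ be an LA-groupoid with $B$ integrable. Set $H=\Pi(B)$ and $\LL=\LL(\Omega)$, with source $\eb$, target $\et$ and product $\circ$. The morphisms $\el$ and $\er$ integrate to maps $\LL\to H$. Since $\er\colon\Omega\to B$ is fibrewise surjective, $(\eb,\er)\colon\LL\to G\times_MH$ is a submersion near each unit. Hence $\LL\times_H\LL$ is a local Lie groupoid integrating $\Omega^{(2)}$.

The product, inversion and unit map of $\Omega\rr B$ thus integrate to smooth operations $\lambda\cdot\lambda'$, $\lambda\ih$ and $h\mapsto1_h$ on small elements. By the uniqueness of local integration, these satisfy the axioms of a double groupoid on small elements. In particular both products are submersions. Note that a small element of $\LL$ lies near some $1_g$, where $g\in G$ is arbitrary.

\section{The path double groupoid and the double monodromy}\label{sec:path}
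Let $\Omega$ be an LA-groupoid with $B$ integrable, and let $H=\Pi(B)$. An element $\xi\in\Pi(\Omega)$ has four edges: its source and target in $G$, and its images in $H$ under $\Pi(\el)$ and $\Pi(\er)$.

\begin{df}
The \textbf{path double groupoid} $\W(\Omega)$ is the double groupoid with sides $G$ and $H$ generated by one square $\langle\xi\rangle$ for each $\xi\in\Pi(\Omega)$, with the edges above, subject to
\begin{equation}\label{rel}
\langle\xi\xi'\rangle=\langle\xi\rangle\circ\langle\xi'\rangle,\qquad
\langle\omega\cdot\omega'\rangle=\langle\omega\rangle\cdot\langle\omega'\rangle.
\end{equation}
In the second relation $(\omega,\omega')$ is any path in $\Omega^{(2)}$, and $\omega\cdot\omega'$ is the pointwise product.
\end{df}

This double groupoid exists. Once the sides are fixed, double groupoids are many-sorted algebras defined by equations, with one sort for each quadruple of edges. So $\W(\Omega)$ is the set of well-formed expressions in the generators and units, modulo the axioms and \eqref{rel}.

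Since idempotents are units, the zero path at $g$ gives the square $1_g$, and a $B$-path of class $h$, seen as a path of units of $\Omega$, gives $1_h$. The elements of $\z_m$ are the $v\in\Omega_{1_m}$ with $\rho v=0$ and $\el v=\er v=0$, so they define constant paths.

\begin{df}
The \textbf{double monodromy group} of $\Omega$ at $m$ is
\[ \N_m(\Omega)=\{v\in\z_m\mid\langle v\rangle=1_m\}. \]
For a double Lie algebroid with $B$ and $D\to B$ integrable, $\W(D)$ and $\N(D)$ are those of the LA-groupoid in Theorem \ref{bch}.
\end{df}

This is a subgroup because $v\cdot w=v+w$ for $v,w\in\z_m$. A morphism of LA-groupoids respects \eqref{rel}. It therefore induces a morphism of path double groupoids and preserves the double monodromy.

\begin{prop}\label{necessary}
Let $\Omega'$ be the LA-groupoid of a double Lie groupoid $\Gamma$, and let $\varphi\colon\Omega\to\Omega'$ be a morphism. Then the composite $\Pi(\Omega)\to\Pi(\Omega')\to\Gamma$ extends to a unique morphism $\W(\Omega)\to\Gamma$. If $\varphi$ is an isomorphism on the cores, then $\N(\Omega)$ is uniformly discrete.
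\end{prop}

\begin{proof}
The morphism $\Pi(\Omega')\to\Gamma$ is given by (L2). It satisfies the second relation in \eqref{rel} by naturality, since the horizontally composable pairs of $\Gamma$ form a Lie groupoid integrating ${\Omega'}^{(2)}$. Pulling $\Gamma$ back to the sides $G$ and $H$, the universal property gives the extension. If $v\in\N(\Omega)$, then $\exp\varphi(v)$ is a unit of $\Gamma$. For small $v$ this forces $\varphi(v)=0$, by (L3).
\end{proof}

\section{The smooth structure}\label{sec:smooth}
This section proves that $\W=\W(\Omega)$ is a double Lie groupoid if $\N(\Omega)$ is uniformly discrete. That hypothesis is not used until Section \ref{charts}. The letter $\ep$ now denotes the composite $\LL\to\Pi(\Omega)\to\W$. By \eqref{rel} and naturality, it preserves both products of small elements.

\subsection{Regular sets of families}\label{regular}
A \textbf{family} at $x\in\W$ is the germ at $0$ of a map $f\colon\R^n\to\W$, for any $n$, with $f(0)=x$ and with four smooth edges. Let $X$ and $Y$ be sets of families at vertically composable squares. Then $X\circ Y$ is the set of pointwise products $f\circ f'$ of those $f\in X$ and $f'\in Y$ that are composable as germs. Define $X\cdot Y$, $X\iv$ and $X\ih$ in the same way. Both products of sets are associative.

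For small $\lambda\in\LL$ set
\[ P(\lambda)=\{\ep u\mid u\colon(\R^n,0)\to(\LL,\lambda)\text{ a smooth germ}\},\qquad \Row(g)=P(1_g). \]
Composability depends only on the edges, and both products of $\LL$ are submersions. Hence, for small elements and small composable pairs,
\begin{equation}\label{loc}
\begin{aligned}
P(\lambda)\circ P(\lambda')&=P(\lambda\circ\lambda'), &\qquad P(\lambda)\iv&=P(\lambda\iv),\\
P(\lambda)\cdot P(\lambda')&=P(\lambda\cdot\lambda'), & P(\lambda)\ih&=P(\lambda\ih).
\end{aligned}
\end{equation}
A set $X$ of families at $x$ is \textbf{vertically regular} if
\begin{gather*}
\Row(\et x)\circ X=X=X\circ\Row(\eb x),\\
X\circ X\iv=\Row(\et x),\qquad X\iv\circ X=\Row(\eb x).
\end{gather*}

\begin{lem}\label{vertical}
The vertically regular sets form a groupoid over $G$ under $\circ$, with units $\Row(g)$. There is a unique morphism $\xi\mapsto P(\xi)$ from $\Pi(\Omega)$ to this groupoid that extends $\lambda\mapsto P(\lambda)$. The set $P(\xi)$ consists of families at $\langle\xi\rangle$.
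\end{lem}

\begin{proof}
The first claim follows from associativity. By \eqref{loc}, $P(\lambda)$ is vertically regular and multiplicative for small $\lambda$. Now apply (L2) and (L1).
\end{proof}

\begin{lem}\label{lift}
Let $X$ be vertically regular at $x$, and choose two adjacent edges of $x$. Any two smooth germs through these edges that agree at the common vertex are the corresponding edges of a member of $X$.
\end{lem}

\begin{proof}
Replacing $X$ by $X\iv$, assume that one of the two edges is the bottom edge. For $\Row(g)$ the claim holds because $(\eb,\er)$ is a submersion on $\LL$, and so is $(\eb,\el)$ by horizontal inversion.

In general let $\gamma$ and $\eta$ be the prescribed bottom and right edges. Since $X\iv\circ X=\Row(\eb x)$, some $f\in X$ has $\eb f=\gamma$. Choose $u\in\Row(\et x)$ with $\eb u=\et f$ and $\er u=\eta\,(\er f)^{-1}$. Then $u\circ f\in X$ is as required. The left edge is treated in the same way.
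\end{proof}

Define $\Col(h)$ to be the image of $h$ under $H=\Pi(B)\to\Pi(\Omega)$ followed by $P$. Then
\[ \Col(hh')=\Col(h)\circ\Col(h'),\qquad \Col(1_m)=\Row(1_m), \]
and $\Col(h)=P(1_h)$ for small $h$. Horizontal inversion preserves $\circ$. So \eqref{loc} and (L1) give $P(\omega)\ih=P(\omega\ih)$ for each path $\omega$, where $\omega\ih$ is the pointwise inverse. In particular $\Col(h)\ih=\Col(h)$.

A set of families is \textbf{horizontally regular} if it satisfies the conditions above with $\circ$, $\Row$, $\et$, $\eb$ and vertical inversion replaced by $\cdot\,$, $\Col$, $\el$, $\er$ and horizontal inversion. It is \textbf{regular} if it is both vertically and horizontally regular.

\begin{lem}\label{interchange}
Let $X_i$ be a set of families at $x_i$, where $\left(\begin{smallmatrix}x_1&x_2\\x_3&x_4\end{smallmatrix}\right)$ is a composable array. Set $h=\er x_1$ and $g=\eb x_1$.
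\begin{enumerate}
\item If $X_1\cdot\Col(h)\subseteq X_1$ and $\Col(h)\cdot X_2\subseteq X_2$, then
\[ (X_1\cdot X_2)\circ(X_3\cdot X_4)\subseteq(X_1\circ X_3)\cdot(X_2\circ X_4). \]
\item If $X_1\circ\Row(g)\subseteq X_1$ and $\Row(g)\circ X_3\subseteq X_3$, then the reverse inclusion holds.
\end{enumerate}
\end{lem}

\begin{proof}
Take $(f_1\cdot f_2)\circ(f_3\cdot f_4)$ with $f_i\in X_i$. Then $\eb f_1\,\eb f_2=\et f_3\,\et f_4$, but $\eb f_1$ may differ from $\et f_3$. The germ $\gamma=(\eb f_1)^{-1}\et f_3$ passes through a unit of $G$. By Lemma \ref{lift} there is $u\in\Col(h)$ with $\el u=\er f_1$ and $\eb u=\gamma$. Then $f_1'=f_1\cdot u\in X_1$ and $f_2'=u\ih\cdot f_2\in X_2$ satisfy
\[ f_1'\cdot f_2'=f_1\cdot f_2,\qquad \eb f_1'=\et f_3,\qquad \eb f_2'=\et f_4. \]
The interchange law of $\W$ rewrites the given family as $(f_1'\circ f_3)\cdot(f_2'\circ f_4)$. This proves (1). Part (2) is the transposed argument, with $u\in\Row(g)$ chosen such that $\et u=\eb f_1$ and $\er u=(\er f_1)^{-1}\el f_2$.
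\end{proof}

\begin{lem}\label{horizontal}
For each path $(\omega,\omega')$ in $\Omega^{(2)}$, one has $P(\omega)\cdot P(\omega')=P(\omega\cdot\omega')$. Each set $P(\omega)$ is regular.
\end{lem}

\begin{proof}
By (L1), the class of $(\omega,\omega')$ is a product of small pairs. Argue by induction on their number. Let $(\lambda,\lambda')$ be the top pair, and set $X_1=P(\lambda)$ and $X_2=P(\lambda')$. Let $X_3$ and $X_4$ be the sets attached to the two components of the remaining product.

The hypothesis of Lemma \ref{interchange}(1) holds by \eqref{loc}, because $\er\lambda$ is small. That of Lemma \ref{interchange}(2) holds by vertical regularity. Hence
\[ P(\omega)\cdot P(\omega')=(X_1\circ X_3)\cdot(X_2\circ X_4)=(X_1\cdot X_2)\circ(X_3\cdot X_4). \]
This equals $P(\omega\cdot\omega')$ by \eqref{loc} and the induction hypothesis. Horizontal regularity follows by multiplying $\omega$, on either side, with a path of units or with $\omega\ih$.
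\end{proof}

\begin{prop}\label{section}
There is an assignment $x\mapsto P_x$ of a regular set of families at $x$ to each $x\in\W$ that preserves both products and both inversions. It satisfies $P_{1_g}=\Row(g)$, $P_{1_h}=\Col(h)$, and $P_{\ep(\lambda)}=P(\lambda)$ for small $\lambda$.
\end{prop}

\begin{proof}
It suffices to show that the regular sets form a double groupoid with sides $G$ and $H$. Indeed, by Lemmas \ref{vertical} and \ref{horizontal} the map $\xi\mapsto P(\xi)$ satisfies \eqref{rel}, so it then extends to $\W$.

The sets $\Row(g)$ and $\Col(h)$ are regular by Lemma \ref{horizontal}, and they are multiplicative in $g$ and in $h$. Each inversion preserves the other product and permutes its units, so it preserves regularity. The interchange law holds for regular sets by Lemma \ref{interchange}.

It remains to check closure under products. Let $X$ and $Z$ be regular at $x$ and $z$, with $\eb x=\et z$. Then $X\circ Z$ is vertically regular, and the interchange law gives
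\begin{align*}
(X\circ Z)\cdot\Col(\er x\,\er z)&=(X\cdot\Col(\er x))\circ(Z\cdot\Col(\er z))=X\circ Z,\\
(X\circ Z)\cdot(X\circ Z)\ih&=(X\cdot X\ih)\circ(Z\cdot Z\ih)=\Col(\el x\,\el z).
\end{align*}
The other two conditions are symmetric to these. Closure under the horizontal product is the transposed argument.
\end{proof}

\subsection{Plots and charts}\label{charts}
A map $f$ from a manifold $S$ to $\W$ is a \textbf{plot} if $f\psi\in P_{f(s)}$ for each $s\in S$ and each smooth germ $\psi\colon(\R^n,0)\to(S,s)$.

\begin{lem}\label{plots}
\begin{enumerate}
\item Products and inverses of plots are plots. So are $1_\gamma$ and $1_\eta$, for smooth maps $\gamma$ to $G$ and $\eta$ to $H$.
\item Near each unit, $\ep$ is a plot, and each germ of a plot at $\ep(\lambda)$ lifts to a smooth germ at $\lambda$.
\item Each member of $P_x$ is the germ of a plot.
\end{enumerate}
\end{lem}

\begin{proof}
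Products, inverses and (2) are covered by Proposition \ref{section}. For $1_\eta$, Lemma \ref{lift} gives locally $u\in\Col(h)$ with $\er u=\eta$, and then $1_\eta=u\ih\cdot u\in\Col(h)$. The case of $1_\gamma$ is similar.

By (1), the squares $x$ for which (3) holds are closed under products and inverses. By (2) they include $\ep(\lambda)$ for all small $\lambda$. These elements generate $\W$, by (L1).
\end{proof}

\begin{lem}\label{injective}
If $\N(\Omega)$ is uniformly discrete, then $\ep$ is injective near each unit of $\LL$.
\end{lem}

\begin{proof}
Let $\ep(\lambda)=\ep(\lambda')$, with $\lambda$ and $\lambda'$ near the same unit. Then $\mu=\lambda'\circ\lambda\iv$ is small and $\ep(\mu)=1_g$ for some $g$. By (L3), $\mu=\exp v$ with $v\in\Omega_g$ small and $\rho v=0$. The edges $\el\mu=\exp(\el v)$ and $\er\mu=\exp(\er v)$ are units of $H$. So $\el v=\er v=0$, by (L3) for $B$.

Thus $w=v\cdot0_{g^{-1}}$ is a small element of $\z$, and $\langle w\rangle=\langle v\rangle\cdot1_{g^{-1}}$ is a unit. Hence $w=0$, so $v=0$ and $\lambda=\lambda'$.
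\end{proof}

\begin{thm}\label{mainLA}
An LA-groupoid $(\Omega;G,B;M)$ is integrable if and only if $B$ is integrable and $\N(\Omega)$ is uniformly discrete. In that case $\W(\Omega)$ is a double Lie groupoid integrating $\Omega$. Each morphism from $\Omega$ to the LA-groupoid of a double Lie groupoid $\Gamma$ then integrates to a unique morphism $\W(\Omega)\to\Gamma$.
\end{thm}

\begin{proof}
The conditions are necessary by Proposition \ref{necessary}. Assume that they hold.

Call an injective plot $\chi\colon S\to\W$ a \emph{chart} if each germ of a plot at a point $\chi(s)$ is of the form $\chi u$, with $u$ a smooth germ at $s$. By this definition, any two charts have open overlaps and smooth transition maps. By Lemmas \ref{plots} and \ref{injective}, each unit $1_g$ has an open neighbourhood $U_g\subseteq\LL$ on which $\ep$ is a chart.

Let $x\in\W$. By Lemmas \ref{lift} and \ref{plots}(3) there is a plot $\sigma\colon V\to\W$, defined on a neighbourhood $V$ of $\eb x$ in $G$, with $\eb\sigma=\mathrm{id}_V$ and $\sigma(\eb x)=x$. Set
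\[ S=\{(\lambda,g)\in U_{\et x}\times V\mid\eb\lambda=\et\sigma(g)\},\qquad\chi(\lambda,g)=\ep(\lambda)\circ\sigma(g). \]
Then $S$ is a manifold, and $\chi$ is an injective plot whose image contains $x$. Let $f$ be the germ of a plot at $\chi(\lambda,g)$. Then $f\circ(\sigma\eb f)\iv$ is the germ of a plot at $\ep(\lambda)$, so it equals $\ep u$ for a smooth germ $u$ at $\lambda$. Hence $f=\chi(u,\eb f)$, and $\chi$ is a chart.

So $\W$ has an atlas, and the smooth maps into $\W$ are exactly the plots. The four edge maps are smooth. By Lemmas \ref{lift} and \ref{plots}(3), the double source map has a local section through each point, so it is a submersion. All the structure maps are smooth by Lemma \ref{plots}(1). Moreover $\W$ is second countable, because countably many of the open sets $\ep(U_g)$ generate it and the products are open maps. Thus $\W$ is a double Lie groupoid. Near each unit, $\ep$ is an open embedding that preserves both products, so the LA-groupoid of $\W$ is $\Omega$.

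The morphism $\W\to\Gamma$ of Proposition \ref{necessary} is smooth near each $1_g$, where it is the local integration of the given morphism. By the generation argument of Lemma \ref{plots}, it sends all plots to smooth maps, so it is smooth. It is unique because small elements generate $\W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ integrate $D$, with LA-groupoid $\Omega'$. Then $B$ and $D\to B$ are integrable. Theorem \ref{bch} gives $\Omega$ and a morphism $\Omega\to\Omega'$ that is an isomorphism on the cores. So $\N(D)$ is uniformly discrete by Proposition \ref{necessary}. The converse and the statement on morphisms follow from Theorems \ref{bch} and \ref{mainLA}.
\end{proof}

\section{Generically injective core-anchors and Poisson groupoids}\label{sec:generic}
This section shows that small monodromy elements spread to nearby points. It deduces Theorem \ref{generic} and then treats symplectic double groupoids.

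\subsection{Small monodromy elements extend to local sections}
\begin{lem}\label{spread}
\begin{enumerate}
\item Let $E$ be a Lie algebroid, and let $v\in\ker\rho$ be small with $[v]=1$. Then $v$ extends to a smooth local section of $E$ whose values have the same properties.
\item Each small $v\in\N(\Omega)$ extends to a smooth local section of $C$ with values in $\N(\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (2), set $\lambda=\exp v$. Then $P(\lambda)=P_{\ep(\lambda)}=\Row(1_m)$, and this set contains the family $m'\mapsto1_{m'}$. So there is a smooth germ $u\colon(M,m)\to(\LL,\lambda)$ with $\ep u(m')=1_{m'}$. As in the proof of Lemma \ref{injective}, $u(m')=\exp v(m')$ with $v(m')\in\N_{m'}(\Omega)$. By (L3), $v(m')$ is smooth in $m'$.

Lemma \ref{vertical} involves only the vertical structure. It therefore holds for any Lie algebroid $E$, with $\Pi(E)$ in place of $\W$, and the same argument gives (1).
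\end{proof}

\begin{cor}\label{denseLA}
An LA-groupoid with $B$ integrable and $\z_m=0$ on a dense set is integrable.
\end{cor}

\begin{proof}
The sections in Lemma \ref{spread}(2) vanish on a dense set, hence everywhere. Apply Theorem \ref{mainLA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $A$ and $B$ be integrable. By Theorem \ref{bch} and Corollary \ref{denseLA}, it suffices to show that $D\to B$ is integrable. Let $\Theta_A\colon D\to TA$ and $\Theta_B\colon D\to TB$ be the anchors. Then $\Theta_A$ is a Lie algebroid morphism from $D\to B$ to $TA\to TM$ \cite{Ma11}, and the latter is integrable because $A$ is.

Let $v\in\ker\Theta_B$ be small with $[v]=1$. Extend it to a local section $b\mapsto v(b)$ as in Lemma \ref{spread}(1). Each $\Theta_Av(b)$ is a small isotropy element of $TA\to TM$ with trivial class, so it vanishes by (L4). In particular $v(b)$ projects to zero in $A$. It is therefore the value at $b$ of the core section of some $c\in C$. The vanishing of the two anchors on $v(b)$ says that $\da_Ac=0$ and $\da_Bc=0$.

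Hence $v(b)=0$ for $b$ in a dense set, and so $v=0$. By (L4), $D\to B$ is integrable.
\end{proof}

\subsection{Symplectic double groupoids}
Let $G\rr M$ be a Poisson groupoid with Lie bialgebroid $(A,A^*)$ and anchors $\rho$ and $\rho_*$. Then $T^*G\rr A^*$ is an LA-groupoid with core $T^*M$ \cite{Ma92}. Its space $\z_m$ is the annihilator of $\rho(A_m)+\rho_*(A_m^*)$.

\begin{thm}\label{poisson}
The Poisson groupoid $G$ is a side of a symplectic double groupoid if and only if $A^*$ is integrable and $\N(T^*G)$ is uniformly discrete. The last condition is automatic if $\rho(A_m)+\rho_*(A_m^*)=T_mM$ on a dense set.
\end{thm}

\begin{proof}
A symplectic double groupoid with side $G$ integrates $T^*G$ \cite{Ma99}. By Theorem \ref{mainLA} and Corollary \ref{denseLA}, it remains to construct the symplectic form on $\W=\W(T^*G)$.

Germs of multiplicative forms on a local Lie groupoid correspond bijectively and naturally to their infinitesimal counterparts, which are linear forms on the Lie algebroid \cite{CMS22}. The canonical form of $T^*G$ corresponds to the symplectic form $\varpi$ of the local symplectic groupoid $\LL$. The canonical form is multiplicative on $T^*G\rr A^*$. Applying the correspondence to $\LL\times_H\LL$ shows that $\varpi$ is also multiplicative for the horizontal product.

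Repeat Section \ref{regular} with pairs $(f,\alpha)$ in place of families $f$, where $\alpha$ is a germ of a $2$-form on $(\R^n,0)$. The forms are added under both products and negated under both inversions. Replace $P(\lambda)$ by the set of pairs $(\ep u,u^*\varpi)$. Then \eqref{loc} still holds, and so the proofs are unchanged. They give sets $\widehat P_x$ of pairs that project onto $P_x$.

If $(f,\alpha)$ and $(f,\alpha')$ lie in $\widehat P_x$, then $(1_{\et f},\alpha-\alpha')\in\widehat P_{1_{\et x}}$. Since $\ep$ is injective near the units and $\varpi$ vanishes on them, $\alpha=\alpha'$. So each germ of a plot carries a well-defined form. By the generation argument of Lemma \ref{plots}, these forms are compatible with reparametrisation and with passing to nearby points. They thus define a $2$-form on $\W$ that extends $\varpi$ and is multiplicative for both products.

The differential of this form is doubly multiplicative and vanishes near $G$, so it vanishes everywhere. The form is multiplicative on $\W\rr G$ and non-degenerate along the units, so it is non-degenerate.
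\end{proof}

Combined with \cite{MX00}, this integrates to a symplectic double groupoid every Lie bialgebroid with $A$ and $A^*$ integrable whose Courant algebroid is transitive on a dense set. In contrast to \cite{Al24}, no Atiyah algebroid has to be integrable.

\section{One surjective core-anchor}\label{sec:onesided}
In this section $\da_B$ is surjective and $N=\ker\da_B$. The section first classifies these double Lie algebroids and then computes their double monodromy.

\subsection{Equivalence with core extensions}
The name in the next definition is taken from \cite{Ob26}.

\begin{df}
A \textbf{core extension} over $M$ consists of Lie algebroid morphisms $\da_A\colon C\to A$ and $\da_B\colon C\to B$ over $M$, with $\da_B$ surjective, and a flat $A$-connection $\nabla^N$ on $N=\ker\da_B$ such that
\[ \nabla^N_{\da_Ac}\,n=[c,n],\qquad\da_A\nabla^N_an=[a,\da_An] \]
for all sections $a$, $c$, $n$ of $A$, $C$, $N$. A morphism of core extensions is a morphism $(\varphi_A,\varphi_B,\varphi_C)$ of the diagrams that intertwines the connections.
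\end{df}

If $\da_A$ is surjective too, the first equation determines $\nabla^N$, and core extensions are the transitive core diagrams of \cite{JM21}.

\begin{thm}\label{equivalence}
The category of double Lie algebroids over $M$ with $\da_B$ surjective is equivalent to the category of core extensions over $M$.
\end{thm}

\begin{proof}
In a linear splitting, a double Lie algebroid is a matched pair of $2$-representations \cite{GJMM18}. This consists of $A$-connections on $C$ and $B$, of $B$-connections on $C$ and $A$, and of curvature tensors $R_A$ and $R_B$. Let $R_\nabla$ be the curvature of the $A$-connection $\nabla$ on $C$. For $b=\da_Bc$ and $b'=\da_Bc'$, the axioms (R2), (R3), (M1), (M2) and (M4) of \cite[Section 2]{JM21} give
\begin{equation}\label{five}
\begin{gathered}
\nabla_ab=\da_B\nabla_ac,\qquad R_A(a,a')b=R_\nabla(a,a')c,\\
\nabla_bc'=[c,c']+\nabla_{\da_Ac'}c,\qquad\nabla_ba=[\da_Ac,a]+\da_A\nabla_ac,\\
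R_B(b,b')a=-\nabla_a[c,c']+[\nabla_ac,c']+[c,\nabla_ac']-\nabla_{\nabla_ba}c'+\nabla_{\nabla_{b'}a}c.
\end{gathered}
\end{equation}
For $c\in\Gamma(N)$, the first four equations say exactly that $\nabla$ restricts to a connection $\nabla^N$ defining a core extension. A change of splitting adds to $\nabla_ac$ a term $\phi(a,\da_Bc)$, with $\phi\in\Gamma(A^*\otimes B^*\otimes C)$ arbitrary. So $\nabla^N$ is intrinsic, and the splittings correspond bijectively to the extensions of $\nabla^N$ to $C$.

Conversely, take a core extension and extend $\nabla^N$ to a connection $\nabla$ on $C$. For $c\in\Gamma(N)$ the first four right-hand sides in \eqref{five} vanish. The fifth, which is skew in $c$ and $c'$, then reduces to $R_\nabla(a,\da_Ac')c=0$. So \eqref{five} defines all the operators. With $C$ in place of $B$, the same formulas describe the comma double Lie algebroid of $\da_A$, and they form a matched pair by \cite[Section 4 and Appendix A]{JM21}. Each axiom for $B$ is the corresponding axiom for $C$, or its image under $\da_B$. Hence the functor is essentially surjective.

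In splittings, a morphism is a triple $(\varphi_A,\varphi_B,\varphi_C)$ together with a tensor $\phi\in\Gamma(A^*\otimes B^*\otimes C')$, subject to the equations in \cite[Section 2.4]{JM21}. Up to the sign convention for $\phi$, one of these reads
\[ \phi(a,\da_Bc)=\nabla'_{\varphi_Aa}\varphi_Cc-\varphi_C\nabla_ac. \]
It has a solution if and only if $\varphi_C$ intertwines the connections on the kernels, and the solution is unique. The remaining equations hold for the comma double Lie algebroids by \cite[Appendix B.1]{JM21}, and they descend as before. So the functor is fully faithful.
\end{proof}

\subsection{The double monodromy of a core extension}
Let $A$ and $B$ be integrable, with $G=\Pi(A)$ and $H=\Pi(B)$. The connection $\nabla^N$ integrates to an action $n\mapsto{}^gn$ of $G$ on the bundle of Lie algebras $N$. So $G$ acts on the simply connected groups $\widetilde N_m$ integrating the fibres. Let $j\colon\widetilde N\to\Pi(C)$ be induced by the inclusion, and set
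\[ \Lambda_m=\ker j\cap\widetilde N_m,\qquad
\Lambda^G_m=\text{the subgroup generated by all }{}^g\Lambda_{m'},\ \ g\colon m'\to m. \]
By the homotopy sequence of \cite{BZ11}, $\Lambda_m$ is the image of $\pi_2$ of the source fibre of $H$ at $m$. These are the monodromy groups in Theorem \ref{onesided}. Write $\da_G=\Pi(\da_A)$ and $\da_H=\Pi(\da_B)$. Both $A$- and $B$-paths lift along a surjective core-anchor, so $\da_H$ is surjective, and so is $\da_G$ if $\da_A$ is.

\begin{proof}[Proof of Theorem \ref{onesided}]
Part (1) is Theorem \ref{equivalence}. For (2), write $C\simeq N\oplus B$ and choose the splitting of $D$ for which $\nabla$ is a direct sum. By \eqref{five}, $D\to B$ is then the semidirect product of the pullback Lie algebroid of $A$ along $B\to M$ with the representation $N$. It is integrated by $(B\times_MG\times_MB)\ltimes N$. Let $\Omega$ be as in Theorem \ref{bch}. The action of $G$ on $N$ is then ${}^gn=0_g\cdot n\cdot0_{g^{-1}}$.

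\emph{Step 1: identities in the core.}
The core of a double groupoid consists of the squares $k$ with $\eb k$ and $\er k$ units. Its product is $k*k'=(k\cdot1_{\et k'})\circ k'$. For a core element $n$ with $\el n$ a unit, set ${}^gn=1_g\cdot n\cdot1_{g^{-1}}$. Set also $[k_2,g,k_1]=k_2\cdot1_g\cdot k_1\ih$. The interchange law gives, as in \cite{BM92},
\begin{gather}
k*n=k\cdot n=({}^{\et k}n)*k,\qquad\et({}^gn)=g\,(\et n)\,g^{-1},\label{conj}\\
\begin{aligned}
{}[k_2',g',k_1']\circ[k_2,g,k_1]&=[k_2'*k_2,\,g,\,k_1'*k_1],\\
[k_3,g',k_2]\cdot[k_2,g,k_1]&=[k_3,\,g'g,\,k_1].
\end{aligned}\label{comma}
\end{gather}
These identities hold in $\W$, and in $\LL$ for small core elements.

The core $\mathcal K$ of $\LL$ is a local Lie groupoid integrating $C$, and $\et$ and $\el$ integrate $\da_A$ and $\da_B$ \cite{Ma92,Ma00}. So $\el\colon\mathcal K\to H$ is a submersion near $M$. Its kernel integrates $N$, and conjugation by $1_g$ integrates the action of $g$. By \eqref{conj} and (L1),
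\begin{equation}\label{crossed}
k\,j(n)\,k^{-1}=j({}^{\da_Gk}n),\qquad\da_Gj({}^gn)=g\,\da_Gj(n)\,g^{-1}
\end{equation}
for all $k\in\Pi(C)$, $g\in G$ and $n\in\widetilde N$. Moreover $\ker\da_H=j(\widetilde N)$. Indeed, lifting small elements of $H$ to $\mathcal K$ defines by (L2) an inverse of $\Pi(C)/j(\widetilde N)\to H$.

\emph{Step 2: the inclusion $\supseteq$.}
By (L2), the restriction of $\ep$ to $\mathcal K$ extends to a morphism $\kappa$ from $\Pi(C)$ to the core of $\W$. It satisfies $\kappa j({}^gn)={}^g(\kappa j(n))$, since both sides are multiplicative in $n$ and agree for small $n$. Hence $\kappa j$ is trivial on $\Lambda^G$. As $\langle v\rangle=\kappa j(\exp v)$ for $v\in\z_m$, the inclusion follows. The square $1_g\cdot\kappa(k)\ih$ has double source $(g,\da_Hk)$, so $\W$ is full.

\emph{Step 3: the inclusion $\subseteq$.}
By \eqref{crossed}, $j(\Lambda^G)$ is normal in $\Pi(C)$ and lies in the kernel of $\da_G$. Set $K=\Pi(C)/j(\Lambda^G)$. The kernel of $\da_H\colon K\to H$ is $\widetilde N/\Lambda^G$, on which $G$ acts.

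Let $\mathcal T$ be the set of triples $(k_2,g,k_1)\in K\times G\times K$, where $k_2$ starts at the target of $g$ and $k_1$ at its source, modulo
\[ (k_2,g,k_1)\sim(k_2\,{}^gn,\,g,\,k_1n),\qquad n\in\widetilde N/\Lambda^G. \]
The bottom, top, left and right edges of a class are $g$, $(\da_Gk_2)\,g\,(\da_Gk_1)^{-1}$, $\da_Hk_2$ and $\da_Hk_1$. Define the products by the formulas \eqref{comma}. Horizontally composable classes have matching representatives, because $\ker\da_H=\widetilde N/\Lambda^G$. By \eqref{crossed} the edges and the products are well defined. The axioms are immediate on representatives, so $\mathcal T$ is a double groupoid. The map $k\mapsto(k,1,1)$ embeds $K$ in it.

Let $\lambda\in\LL$ be small, and set $g=\eb\lambda$. Choose a small $k_1\in\mathcal K$ with $\el k_1=\er\lambda$. Then $k_2=\lambda\cdot k_1\cdot1_{g^{-1}}$ lies in $\mathcal K$, and $\lambda=[k_2,g,k_1]$. Another choice $k_1*n$ replaces $k_2$ by $k_2*{}^gn$. So $\lambda$ has a well-defined image in $\mathcal T$. By \eqref{comma} this map preserves both products of small elements.

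By (L2) it extends to $\Pi(\Omega)$, and by (L1) for $\Omega^{(2)}$ the extension satisfies \eqref{rel}. This gives a morphism $\W\to\mathcal T$ that sends $\langle v\rangle$ to $(j(\exp v),1,1)$ for $v\in\z_m$. If $\langle v\rangle=1_m$, then $j(\exp v)$ is trivial in $K$. Since $\ker j\subseteq\Lambda^G$, this means $\exp v\in\Lambda^G_m$.
\end{proof}

\begin{cor}
Let $\da_B$ be surjective, and let $A$ and $B$ be integrable. Then $D$ integrates to a full double Lie groupoid in each of the following cases.
\begin{enumerate}
\item The source fibres of $H$ have trivial $\pi_2$.
\item $C$ is integrable and $\Lambda$ is $G$-invariant. The invariance is automatic if $\da_A$ is surjective.
\end{enumerate}
\end{cor}

\begin{proof}
In case (1), $\Lambda^G$ is trivial. Each $v\in\z_m$ is central in $N_m$, because $[v,n]=\nabla^N_{\da_Av}n=0$, and $\exp$ is injective on the centre of the Lie algebra of a simply connected group. So $\N(D)=0$.

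In case (2), $\Lambda^G=\Lambda$. So $\N(D)$ consists of elements with $[v]=1$ in $\Pi(C)$, and it is uniformly discrete by (L4). If $\da_A$ is surjective, then so is $\da_G$, and $\Lambda$ is invariant by \eqref{crossed}.
\end{proof}

The last case is the integration theorem of \cite{JM21}. The invariance of $\Lambda$ cannot simply be omitted.

\begin{ex}
Let $M=S^2\times\R$ and $A=TM$, and let $B\subseteq TM$ be tangent to the spheres. Let $C=B\oplus\R$ be the central extension defined by the area form of $S^2\times\{\tau\}$ multiplied by $e^\tau$. Let $\da_A$ be its anchor and $\nabla^N$ the trivial connection. This is a core extension with $\z=N$ and $\Lambda_{(p,\tau)}=4\pi e^\tau\Z$. So $A$, $B$ and $C$ are integrable. But $\Lambda^G_m=\R$, so $D$ is not integrable.
\end{ex}

\section{A double Lie algebra that is not integrable}\label{sec:example}
This section proves Theorem \ref{counter}. All Lie algebroids are real, but they are described in complex coordinates.

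Let $\Omega_1=\CC\times\CC^3\to\CC$ have base coordinate $x$ and fibre coordinates $\alpha,\beta,\zeta$. Define its Lie algebroid differential by
\begin{equation}\label{structure}
dx=x\alpha+x^2\beta,\qquad d\alpha=0,\qquad d\beta=-\alpha\wedge\beta,\qquad d\zeta=-x\,\alpha\wedge\beta.
\end{equation}
One checks that $d^2=0$. Let $\mathfrak b=\CC^2$ be the Lie algebra defined by the two middle equations. Make $\Omega_1\rr\mathfrak b$ a groupoid over the group $(\CC,+)$ by
\begin{gather*}
\er(x;\alpha,\beta,\zeta)=(\alpha,\beta),\qquad\el(x;\alpha,\beta,\zeta)=(\alpha+2x\beta,\beta),\\
(x';\alpha+2x\beta,\beta,\zeta')\cdot(x;\alpha,\beta,\zeta)=(x+x';\alpha,\beta,\zeta+\zeta').
\end{gather*}
These maps respect \eqref{structure}, because $d(x\beta)=0$ and, on composable pairs,
\[ d(x+x')=(x+x')\alpha+(x+x')^2\beta,\qquad d(\zeta+\zeta')=-(x+x')\,\alpha\wedge\beta. \]
So $\Omega_1$ is an LA-group. Its core is the $\zeta$-line, and both core-anchors vanish. It was found by twisting the decomposition $\mathfrak{sl}_2(\CC)=\CC\oplus\mathfrak b$ with the Cartan $3$-form, but this is not used below.

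\begin{prop}
The number $8\pi^2$ lies in $\N(\Omega_1)$.
\end{prop}

\begin{proof}
Pull $\Omega_1|_{\CC^*}$ back to the universal cover of $\CC^*$, with coordinate $w=\log x$. The forms $dw=\alpha+x\beta$, $\alpha$ and $\zeta-w\alpha$ are closed and form a coframe. So the pullback is the product of $T\CC$ with the abelian Lie algebra $\CC^2$.

Consider a path in $\Omega_1$ whose base path is a loop at $x_0\in\CC^*$ with winding number zero, and for which $\int\alpha=0$. It is then homotopic to the constant path $(x_0;0,0,c)$, where
\[ c=\int(\zeta-\alpha\log x). \]
By \eqref{rel}, its square in $\W(\Omega_1)$ is $\langle c\rangle\cdot1_{x_0}$.

Let $u(t)$ be a loop in $\CC\setminus\{0,1\}$, based at $2$, that is the commutator of simple loops around $0$ and $1$. Both $\log u$ and $\log(u-1)$ return to their initial values along it. An iterated integral over a commutator is the determinant of the periods, so
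\[ J:=\int\log(u-1)\,d\log u=-\int\log u\,d\log(u-1)=\pm(2\pi i)^2. \]
Set $a=\dot u/u-\dot u/(u-1)$, so that $\int a\,dt=0$. By \eqref{structure},
\[ \omega=(1;a,-a,0),\qquad\omega'=(u-1;-a,-a,0) \]
are paths in $\Omega_1$. They satisfy $\er\omega'=\el\omega$ at each time, and $\omega'\cdot\omega=(u;a,-a,0)$. The constants $c$ of $\omega$, $\omega'$ and $\omega'\cdot\omega$ are, in this order,
\[ 0,\qquad\int a\log(u-1)\,dt=J,\qquad-\int a\log u\,dt=-J. \]
The relation $\langle\omega'\cdot\omega\rangle=\langle\omega'\rangle\cdot\langle\omega\rangle$ now gives $\langle-J\rangle=\langle J\rangle$. Hence $2J=\mp8\pi^2$ lies in $\N(\Omega_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
The last step combines two copies with incommensurable periods, as Henriques does for string Lie $2$-algebras \cite{He08}. Let $\Omega$ be the quotient of $\Omega_1\times\Omega_1$ that retains of $(\zeta_1,\zeta_2)$ only $\operatorname{Re}(\zeta_1+\sqrt2\,\zeta_2)$. It is a source-simply connected LA-group over $G=\CC^2$, with $B=\mathfrak b\oplus\mathfrak b$ and $C=\z=\R$. Let $D$ be its double Lie algebroid.

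The two morphisms $\Omega_1\to\Omega$ show that $\N(D)$ contains $8\pi^2(\Z+\sqrt2\,\Z)$, which is dense in $\R$. By Theorem \ref{main}, $D$ is not integrable.

The Lie algebroid $D\to B$ is integrated by $\Omega\rr B$. The orbits of $\Omega\to G$ are products of copies of $\CC^*$ and $\{0\}$. So are those of $D\to A$, whose anchor is the linearisation $dx_i=x_i\alpha_i$. All these orbits have trivial $\pi_2$, so both Lie algebroids are integrable by \cite{CF03}.
\end{proof}

\end{document}
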